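# Pointwise accuracy of modulation theory for localized pulses in the defocusing modified Korteweg–de Vries equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that modulation theory gives the solution of the defocusing modified Korteweg–de Vries equation point by point, including the phase of the oscillations. The error is $O(\varepsilon^{1/2})$, where $\varepsilon$ is the ratio of the dispersion length to the pulse length. The initial pulse is a compactly supported hump with analytic flanks and square-root edges, and its scattering data are not modified. For a pulse with a smooth top, the estimate holds at every time and almost every point, however many phases the wave has. Under a convexity condition on the steepening flank, the dispersive shock remains quasi-simple for all times, and the estimate is locally uniform away from four curves.

## I. Introduction

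When a long pulse breaks in a weakly dispersive medium, its steep front is replaced by an expanding zone of fast oscillations, called a dispersive shock wave (DSW) [1,2]. Following Gurevich and Pitaevskii [3], one describes this zone by a periodic wave whose Riemann invariants obey the Whitham equations [4]. If the pulse breaks at its boundary with the medium at rest, only two invariants vary and the shock is called quasi-simple. Such shocks were studied for the Korteweg–de Vries (KdV) equation in Refs. [5,6].

Calazans de Brito, Gammal, and Kamchatnov [7] recently treated quasi-simple shocks of the defocusing modified KdV (mKdV) equation,
$$u_t-6u^2u_x+\varepsilon^2u_{xxx}=0,\qquad u(x,0)=u_0(x).\tag{1}$$
They solved the Whitham equations by the hodograph method, obtained the phase up to a constant, and found good agreement with simulations for two pulses. Their theory is formal. It assumes that the wave stays quasi-simple, sets the phase constant to zero in the examples, and gives no error estimate.

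The classical rigorous theory of Lax and Levermore [8] and of Deift, Venakides, and Zhou [9] replaces the scattering data by their WKB approximation, which changes the initial condition (see the review [10]). Claeys and Grava [11] kept the exact scattering data of analytic KdV pulses in their analysis of the breaking point. Quastel and Rodriguez [12] obtained the KdV limit for all $L^2$ data, but it is a weak limit and does not resolve the oscillations. Pointwise results are known for the mKdV equation with step-like data (see [13] and references therein) and for the Benjamin–Ono equation [14]. For KdV, the solvability of the Whitham equations was studied by Tian [15], and the phase was expressed through the hodograph potential by Grava and Klein [16].

In this work, we prove three statements about the exact solution of Eq. (1) for the pulses defined in Section II.

1. If the pulse has a smooth top, then for every $t\ge0$ and almost every $x$ the solution equals a modulated finite-gap wave, with all phases specified, up to $O(\varepsilon^{1/2})$. The wave need not be quasi-simple or single-phase.
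2. For single-phase waves, including those with three varying invariants, the profile and the phase are explicit and contain no free constant.
3. Under condition (25) below, the hodograph equations of Ref. [7] are uniquely solvable at all times after breaking, and their solution describes $u$ with a locally uniform error $O(\varepsilon^{1/2})$. Both pulses of Ref. [7] are covered.

We use the steepest descent scheme of Ref. [9]. The main difficulty is that the WKB formula for the exact reflection coefficient fails at three real spectral points, and the edges of the pulse spoil it off the real axis.

Section II gives the scattering estimates, and Section III describes the modulated wave. Section IV proves the error estimate at all points that we call regular. Section V constructs the global quasi-simple solution, and Section VI gives examples. The Appendix shows that almost every point is regular for a general pulse with a smooth top.

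## II. Initial pulse and its scattering data

### A. Class of pulses

We take $u_0=\sqrt{r_0}$; negative pulses follow from the symmetry $u\to-u$. The function $r_0$ is continuous, vanishes outside $[0,\ell]$, and is real-analytic on the closed intervals $[0,x_m]$ and $[x_m,\ell]$. It satisfies $r_0'>0$ on $[0,x_m)$ and $r_0'<0$ on $(x_m,\ell]$.

The top is either *smooth* ($r_0$ is analytic at $x_m$ and $r_0''(x_m)<0$) or a *corner* (both one-sided slopes are nonzero). We write $r_m=u_m^2=r_0(x_m)$ and denote the two branches of the inverse function by $\bar x_1(r)\le\bar x_2(r)$.

Throughout, $z=\lambda^2$. For $\operatorname{Im}\lambda\ge0$ let
$$p(x,\lambda)=\sqrt{\lambda^2-r_0(x)},\qquad \Lambda(x,\lambda)=\int_0^xp\,dx',\tag{2}$$
with $p\sim\lambda$ at infinity, so that $\operatorname{Im}p\ge0$. For $-u_m<\lambda<u_m$ define
$$\begin{aligned}\rho&=\operatorname{Re}\Lambda(x_m,\lambda)=\lambda^3\int_0^1\bar x_1'(zv)\sqrt{1-v}\,dv,\\ \tau&=\operatorname{Im}\Lambda(\ell,\lambda)=\frac12\int_z^{r_m}\frac{\bar x_2(r)-\bar x_1(r)}{\sqrt{r-z}}\,dr.\end{aligned}\tag{3}$$
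Both functions are analytic on this interval, and we put $\tau=0$ outside it. We also need
$$f(z)=\rho'(\lambda)=z\int_0^1\frac{\bar x_1'(zv)\,dv}{\sqrt{1-v}}.\tag{4}$$
The limit $\rho'(u_m-0)=\int_0^{x_m}u_m(r_m-r_0)^{-1/2}dx$ is finite for a corner and infinite for a smooth top.

For a smooth top, $\bar x_{1,2}$ are the two branches of an analytic function of $\sqrt{r_m-r}$. Termwise integration shows that $\tau$ continues analytically through $u_m$, with $\tau'(u_m)<0$, and that
$$\rho=\frac{\tau}{2\pi}\ln(u_m-\lambda)+\text{a function analytic at }u_m.\tag{5}$$

A hat marks quantities of the mirror pulse $u_0(\ell-x)$. Thus $\hat\tau=\tau$ and $\rho+\hat\rho=\operatorname{Re}\Lambda(\ell,\lambda)$.

### B. Riemann–Hilbert problem

With the Pauli matrices $\sigma_j$, the scattering problem is
$$\varepsilon\psi_x=(-i\lambda\sigma_3+u_0\sigma_1)\psi.\tag{6}$$
The Jost solution equals $(0,e^{i\lambda x/\varepsilon})^T$ for $x\ge\ell$. Its value at $x=0$ is denoted by $(b,a)^T$, and $R=b/a$.

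For $\operatorname{Im}\lambda\ge0$, Eq. (6) shows that $|\psi_2|^2-|\psi_1|^2$ does not increase with $x$. Hence $|\psi_1|<|\psi_2|$ for the Jost solution. In particular, $a\ne0$ and $R$ is analytic with $|R|<1$. On the real axis, $1-|R|^2=|a|^{-2}$.

Put $\theta=\lambda x+4\lambda^3t$. Let $M(\lambda)$ be analytic off the real axis, tend to $I$ at infinity, and satisfy
$$M_+=M_-\begin{pmatrix}1&Re^{-2i\theta/\varepsilon}\\-\bar Re^{2i\theta/\varepsilon}&|a|^{-2}\end{pmatrix}.\tag{7}$$
Then
$$u(x,t)=2i\lim_{\lambda\to i\infty}\lambda M_{12}.\tag{8}$$

For Schwartz data this is classical [17]. Our $u_0$ lies in $H^{3/4}$, and Eq. (1) is globally well posed in $H^s$ for $s>1/4$ [18]. The mollifications of $u_0$ converge in $H^{3/4}\cap L^1$ and have bounded total variation. Their reflection coefficients are therefore uniformly $O(1/\lambda)$ and converge in $L^2\cap L^\infty$. The solutions of Eq. (7) then converge, and the equation $\varepsilon M_x=-i\lambda[\sigma_3,M]+u\sigma_1M$ survives in the limit. Since $R\in L^1$, as shown below, letting $\lambda\to i\infty$ in it gives Eq. (8).

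### C. Quasiclassical estimates

The substitution $\psi=e^{\eta\sigma_2}\tilde\psi$ gives
$$\tilde\psi_x=\Big(-\frac{ip}{\varepsilon}\sigma_3-\eta_x\sigma_2\Big)\tilde\psi,\qquad\eta=\frac14\ln\frac{\lambda+u_0}{\lambda-u_0}.\tag{9}$$
Fix $x_*\le x_m$, mark values at $x_*$ by an asterisk, and define $\mathcal T$ by $\psi(0)=\mathcal T\psi(x_*)$. We claim that for $\operatorname{Im}\lambda\ge0$
$$\mathcal T=e^{-i\Lambda_*/\varepsilon}\left[\begin{pmatrix}e^{2i\Lambda_*/\varepsilon}&\kappa\\0&1\end{pmatrix}+O(\varepsilon^{1/2})\right]e^{-\eta_*\sigma_2}\tag{10}$$
in the following two cases.

*No turning point.* If $p$ stays away from zero on $[0,x_*]$, then $\kappa=0$. On $[0,\varepsilon/|\lambda|]$ the coupling $\eta_x$ has $L^1$ norm $O(\varepsilon^{1/2}|\lambda|^{-3/2})$. On the rest of the interval we extract from $\tilde\psi$ the factor $I+\varepsilon\eta_x\sigma_1/(2p)$, which differs from $I$ by the same order. The remaining coupling is $O(\varepsilon|\lambda|^{-2}x^{-3/2})$, so its $L^1$ norm is again of that order. The uncoupled propagator, with its scalar factor removed, is bounded by one because $\operatorname{Im}p\ge0$. Gronwall's inequality gives Eq. (10) with the error $O(\varepsilon^{1/2}|\lambda|^{-3/2})$.

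*One turning point.* If $x_*=x_m$ and $\lambda$ is near a point of $(0,u_m)$, then $\kappa=-e^{2i\rho/\varepsilon}$. Near the turning point $x_1=\bar x_1(z)$, the function
$$\phi=(\psi_1-i\psi_2)(\lambda+u_0)^{-1/2}=p^{-1/2}(\tilde\psi_1-i\tilde\psi_2)$$
obeys $\varepsilon^2\phi_{xx}=(r_0-\lambda^2+\varepsilon^2q_0)\phi$ with analytic $q_0$.

Put $S=\int_{x_1}^xp\,dx'$. The uniform Airy approximation [19, Chap. 11] gives two connection formulas, with relative error $O(\varepsilon)$ in each exponential and in its derivative. The solution $p^{-1/2}e^{iS/\varepsilon}$ inside the barrier becomes $p^{-1/2}(e^{iS/\varepsilon}-ie^{-iS/\varepsilon})$ in front of it. The solution $p^{-1/2}e^{-iS/\varepsilon}$ in front of the barrier keeps its form inside. Using the first case on the adjoining intervals gives Eq. (10). Here $|\kappa|\le1$ because $\rho'>0$. Negative $\lambda$ follow by complex conjugation.

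Since $\sigma_2\psi(\ell-x)$ solves the mirror problem, the transfer matrix of the whole pulse is $\mathcal T\hat{\mathcal T}^T$, with both factors taken up to the top. The factors containing $\eta_*$ cancel, and we obtain
$$a=a_0\,[1+O(\varepsilon^{1/2})],\quad a_0=e^{i[\lambda\ell-\Lambda(\ell,\lambda)]/\varepsilon},\qquad R=\kappa+O(\varepsilon^{1/2}).\tag{11}$$
These estimates are locally uniform in $\operatorname{Im}\lambda\ge0$ away from $0$ and $\pm u_m$. For real $|\lambda|\ge u_m+\delta$ we have $R=O(\varepsilon^{1/2}|\lambda|^{-3/2})$. On the real axis, the same transfer matrix gives $\hat R=\bar be^{2i\lambda\ell/\varepsilon}/a$.

Near $\lambda=0$ we use the solution with $\psi(x_m)=(-1,1)^T$ and put $D=\psi_2(0)$. By the monotonicity of $|\psi_2|^2-|\psi_1|^2$, the entire function $D$ has no zeros in $\operatorname{Im}\lambda\ge0$. Away from $0$ and $\pm u_m$, Eq. (10) gives
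$$D=D_0\,[1+O(\varepsilon^{1/2})],\qquad D_0=(\cosh\eta_*+i\sinh\eta_*)\,e^{-i\Lambda(x_m,\lambda)/\varepsilon}.\tag{12}$$
The prefactor of $D_0$ has no zeros and is real on $(-u_m,u_m)$, so $\bar D_0/D_0=e^{2i\rho/\varepsilon}$ there.

For real $\lambda$, the transfer matrix over any interval and its inverse are bounded by $\exp(\varepsilon^{-1}\int u_0\,dx)$. We use this bound on short intervals at the ends of the pulse, and the estimate without turning points between them. Let $\tau_1=\int_0^{x_m}u_0\,dx$. Then for each $\delta>0$ there is $c_0>0$ such that, for real $|\lambda|\le c_0$ and small $\varepsilon$,
$$\big|\varepsilon\ln|a|-\tau(0)\big|\le\delta,\quad\big|\varepsilon\ln|D|-\tau_1\big|\le\delta,\quad\Big|R+\frac{\bar D}{D}\Big|\le2e^{-2(\tau_1-\delta)/\varepsilon}.\tag{13}$$
For the last bound, note that this solution equals $(-\bar D,D)^T$ at $x=0$. Its Wronskian with the Jost solution is thus $-aD(R+\bar D/D)$. Evaluated at $x_m$, the same Wronskian has modulus at most $2e^{[\tau(0)-\tau_1]/\varepsilon}$.

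## III. Modulation theory and DSW structure

### A. Phase function

As in Refs. [8–10], the modulation at a point $(x,t)$ is encoded in
$$\Theta=\theta+g,\qquad g(\lambda)=\frac1\pi\int\frac{U(s)\,ds}{s-\lambda},\qquad\Phi=\Theta'-\rho'.\tag{14}$$
Boundary values are taken from above, so $\operatorname{Im}\Theta=U$. The even function $U\in H^1(\mathbb R)$ must satisfy $0\le U\le\tau$ and, almost everywhere on $(-u_m,u_m)$,
$$\operatorname{Re}\Phi\le0\ \text{ where }U<\tau,\qquad\operatorname{Re}\Phi\ge0\ \text{ where }U>0.\tag{15}$$
These are the optimality conditions of the strictly convex functional (A1), so $U$ is unique.

An interval where $0<U<\tau$ is a *band*. A *gap* is either a *void* ($U=0$) or a *saturated interval* ($U=\tau$). We call $(x,t)$ *regular* if:

- (i) $(-u_m,u_m)$ consists of finitely many alternating gaps and bands of positive length, beginning and ending with a gap;
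- (ii) $\operatorname{Re}\Phi\neq0$ inside the gaps, and it stays away from zero near $\pm u_m$;
- (iii) at each band end, $\operatorname{Re}\Phi$ vanishes in the gap exactly as the square root of the distance.

The squares of the band ends play the role of the Riemann invariants. By Eq. (15), the phase $\Omega_j=2(\operatorname{Re}\Theta-\rho)$ is constant on the $j$th band. It changes sign under $\lambda\to-\lambda$, so it vanishes on a band containing the origin.

### B. Multiphase and periodic waves

For bands $(a_j,b_j)$ and real phases $\alpha_j$, let $N$ be analytic off the bands, with $N(\infty)=I$ and
$$N_+=N_-\begin{pmatrix}0&-e^{-i\alpha_j}\\e^{i\alpha_j}&0\end{pmatrix},\qquad Q(\alpha)=2i\lim_{\lambda\to\infty}\lambda N_{12}.\tag{16}$$
This problem has a unique solution with at most inverse fourth-root singularities at the band ends. The solution is expressed in theta functions, has $\det N=1$, and is smooth and periodic in the phases, so its bounds are uniform in them [9,20,21]. The function $Q$ is the finite-gap wave. For zero phases,
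$$N=\exp\Big(\frac{\sigma_2}{4}\sum_j\ln\frac{\lambda-a_j}{\lambda-b_j}\Big),\qquad Q=\frac12\sum_j(b_j-a_j).\tag{17}$$
Thus $Q=0$ if there are no bands, and $Q=\sqrt r$ for the single band $(-\sqrt r,\sqrt r)$.

A single-phase wave has the bands $(-\lambda_1,\lambda_1)$ and $\pm(\lambda_2,\lambda_3)$, where $\lambda_i=\sqrt{r_i}$ and $0\le r_1<r_2<r_3$. The quasi-simple case is $r_1=0$. Let $y^2=\prod_i(z-r_i)$ with $y\sim\lambda^3$, and put
$$m=\frac{r_3-r_2}{r_3-r_1},\quad L=\int_{r_2}^{r_3}\frac{dz}{|y|}=\frac{2K(m)}{\sqrt{r_3-r_1}},\quad k=\frac{2\pi}L,\quad V=-2(r_1+r_2+r_3).$$

Write the phases on the outer bands as $\pm k\chi$. The function
$$\Pi=\frac yL\int_{r_2}^{r_3}\frac{ds}{|y(\sqrt s)|(z-s)}=\lambda+O(1/\lambda)$$
satisfies $\Pi_++\Pi_-=\pm k$ on these bands and $\Pi_++\Pi_-=0$ on the central one. The jumps of $Ne^{-i\Pi\chi\sigma_3}$ are therefore independent of $\chi$. By Liouville's theorem, this matrix solves $\psi_\chi=(-i\lambda\sigma_3+Q\sigma_1)\psi$.

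By the same theorem and the symmetry $N(-\lambda)=\sigma_1N(\lambda)\sigma_1$,
$$\mathcal L=yN\sigma_3N^{-1}=(\lambda^3+A\lambda)\sigma_3+i(Q\lambda^2+B)\sigma_1+C\lambda\sigma_2.$$
The identity $\mathcal L^2=y^2$ gives $2A=Q^2+V/2$. The equation $\mathcal L_\chi=[-i\lambda\sigma_3+Q\sigma_1,\mathcal L]$ gives $B_\chi=0$, $C=-iQ_\chi/2$, and $C_\chi=2i(B-QA)$. At $\chi=0$, Eq. (17) gives $B=-\lambda_1\lambda_2\lambda_3$ and $C=0$. Hence
$$Q_{\chi\chi}=2Q^3+VQ+4\lambda_1\lambda_2\lambda_3,\qquad Q(0)=\lambda_1-\lambda_2+\lambda_3,\quad Q_\chi(0)=0,\tag{18}$$
whose solution is
$$Q=\lambda_2+\lambda_3-\lambda_1-\frac{2(\lambda_2-\lambda_1)(\lambda_3-\lambda_1)}{\lambda_3-\lambda_1-(\lambda_3-\lambda_2)\operatorname{sn}^2(\sqrt{r_3-r_1}\,\chi,m)}.\tag{19}$$

### C. Phase shift

At infinity, $\lambda\Theta/y=4t\lambda+(x-Vt)/\lambda+O(\lambda^{-3})$. Cauchy's theorem gives
$$\int_0^\infty\operatorname{Im}\frac{\Theta}{y}\,dz=-\pi(x-Vt).\tag{20}$$
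On $(r_2,r_3)$ we have $y=i|y|$ and $\operatorname{Re}\Theta=\rho+\Omega/2$. On $(0,r_1)$ we have $y=-i|y|$ and $\operatorname{Re}\Theta=\rho$. Therefore
$$\Omega=k(x-Vt-W),\qquad\pi W=\int_{r_2}^{r_3}\frac{\rho\,dz}{|y|}-\int_0^{r_1}\frac{\rho\,dz}{|y|}-\int_{\rm sat}\frac{\tau\,dz}{y},\tag{21}$$
where the last integral runs over the saturated intervals with $\lambda>0$. The phase $\Omega/\varepsilon$ corresponds to $\chi=(x-Vt-W)/\varepsilon$ in Eq. (19).

For $r_1=0$ and a void central gap, $W$ is the potential $W^A$ of Ref. [7] if $(r_3,r_m)$ is a void, and $W^B$ if it is saturated. In the notation of that paper, $\Psi^A=\rho/(\pi\lambda)$ and $\Psi^B=-\tau/(\pi\lambda)$.

## IV. Accuracy of the modulation theory

Let $(x,t)$ be regular. Each transformation below is defined for $\operatorname{Im}\lambda>0$ and extended by the symmetry $M(\lambda)=\sigma_1\overline{M(\bar\lambda)}\sigma_1$. The constants $c,C>0$ do not depend on $\varepsilon$.

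### A. Bands

Choose one point in each band on $\lambda>0$. In a band containing the origin, choose the small number $c_0$ of Eq. (13). The semicircles through these points, centered at the origin, divide the half-plane into zones.

We put $M^{(1)}=M\,(d\,e^{ig/\varepsilon})^{\sigma_3}$, where

- $d=1$ in a zone that borders on voids;
- $d=a_0/a$ in a zone that borders on saturated intervals;
- $d=D_0/D$ in the half-disk $|\lambda|<c_0$, if the origin lies in a band.

This leaves Eq. (8) unchanged. By Eqs. (11) and (12), the jumps on the semicircles are $I+O(\varepsilon^{1/2})$. On the real axis the jump is
$$\begin{pmatrix}|d|^2e^{-2U/\varepsilon}&Z\bar d/d\\-\bar Zd/\bar d&|ad|^{-2}e^{2U/\varepsilon}\end{pmatrix},\qquad Z=Re^{-2i\operatorname{Re}\Theta/\varepsilon}.\tag{22}$$

For $d=1$, on a band and away from its ends, Eq. (11) shows that this is the jump (16) with $\alpha_j=\Omega_j/\varepsilon$, up to $O(\varepsilon^{1/2})$.

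The same holds on $(-c_0,c_0)$ when $d=D_0/D$. There Eq. (13) gives $Z\bar d/d=-1+O(e^{-c/\varepsilon})$ and $|d|^{\pm1}\le e^{C\delta/\varepsilon}$. Since $0<U(0)<\tau(0)$, the diagonal entries are exponentially small once $\delta$ and $c_0$ are small enough.

For $d=a_0/a$, put $\hat\Theta=\Lambda(\ell,\lambda)-\Theta$. Then $\operatorname{Im}\hat\Theta=\tau-U$ and $\operatorname{Re}\hat\Theta-\hat\rho=\rho-\operatorname{Re}\Theta$. After conjugation by $\sigma_2$, the matrix (22) becomes the matrix with $d=1$ built from $\hat R$ and $\hat\Theta$. A saturated interval is thus a void of the mirror pulse, and it remains to treat voids.

### B. Gaps

We include the half-lines $|\lambda|\ge u_m$ in the outer gaps. On a void $\Theta$ is real, hence analytic, and the jump factorizes as
$$\begin{pmatrix}1&0\\-\bar Z&1\end{pmatrix}\begin{pmatrix}1&Z\\0&1\end{pmatrix}.$$
In the spirit of Ref. [17], we split $R$ into an analytic part and a small remainder. We cover the void by finitely many overlapping intervals $I_j$ and choose functions $R_j$, analytic in thin rectangles above them, such that $Z_j=R_je^{-2i\Theta/\varepsilon}$ obeys
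$$|Z-Z_j|\le C\varepsilon^{1/2}\ \text{ on }I_j,\qquad|Z_j|\le Ce^{-c\operatorname{Im}\lambda/\varepsilon}\ \text{ above }I_j.\tag{23}$$
The second bound is needed only outside small disks around the band ends. There are four choices.

1. For $0<|\lambda|<u_m$, take $R_j=-e^{2i\rho/\varepsilon}$. The bounds follow from Eq. (11) and $\Theta'<\rho'$.
2. Near the origin, take $R_j=R$. Here $|R|<1$ and $\Theta'(0)<\rho'(0)=0$.
3. Near $\pm u_m$, condition (ii) lets us fix $x_*<x_m$ with $\partial_\lambda\Lambda(x_*,u_m)>\Theta'(u_m)$. Take $R_j=e^{2i\Lambda_*/\varepsilon}\tilde\psi_1(x_*)/\tilde\psi_2(x_*)$, built from the exact Jost solution. The ratio is analytic and bounded, because $|\psi_1|<|\psi_2|$ and $|\tanh\eta_*|$ is bounded away from one. The first bound follows from Eq. (10), since $[0,x_*]$ contains no turning point.
4. For $|\lambda|>u_m+\delta$, take $R_j=0$.

The second and third choices need no asymptotic formula for $R$ at the points where the WKB approximation fails.

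We open a thin lens above the void and cut it by vertical segments in the middle of the overlaps. In the $j$th piece we put $M^{(2)}=M^{(1)}\begin{pmatrix}1&-Z_j\\0&1\end{pmatrix}$, and elsewhere $M^{(2)}=M^{(1)}$. On the real axis this replaces $Z$ by $Z-Z_j$, so the jump is $I+O(\varepsilon^{1/2})$. On the top of the lens, outside the disks, the jump is exponentially close to $I$.

The jump on a vertical segment is determined by $Z_j-Z_{j+1}$. By Eq. (23), the function $(Z_j-Z_{j+1})e^{-ic\lambda/\varepsilon}$ is bounded in the rectangle above the overlap and is $O(\varepsilon^{1/2})$ on its base. On the segment, the harmonic measure of the base is at least $1-C\operatorname{Im}\lambda$. The two-constants theorem gives, for small $\varepsilon$,
$$|Z_j-Z_{j+1}|\le C\varepsilon^{1/2}\exp\big[(C|\ln\varepsilon|-c/\varepsilon)\operatorname{Im}\lambda\big]\le C\varepsilon^{1/2}.$$

### C. Band ends and error estimate

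Let $\lambda_e$ separate a void on its left from a band on its right. The opposite arrangement follows from $\lambda\to-\lambda$. Since $\Phi$ is real on one side and imaginary on the other, $\Phi^2$ is analytic at $\lambda_e$. By (iii), its zero there is simple. Hence
$$\tfrac23\zeta^{3/2}=-i(\Theta-\rho-\Omega_j/2)/\varepsilon$$
defines a conformal coordinate $\zeta$ that is positive on the band. We let the lens boundary follow $\arg\zeta=\pm2\pi/3$.

After a constant diagonal conjugation, the jumps on the band and on the upper and lower rays are
$$\begin{pmatrix}e^{-\frac43\zeta^{3/2}}&-1\\1&0\end{pmatrix}+O(\varepsilon^{1/2}),\qquad\begin{pmatrix}1&-e^{\frac43\zeta^{3/2}}\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\e^{\frac43\zeta^{3/2}}&1\end{pmatrix},$$
and the jump on the void is $I+O(\varepsilon^{1/2})$. If we drop the errors and multiply on the right by $i\sigma_2$ in the upper half-disk, we obtain the standard Airy problem [21]. It provides a matrix $P$ with these jumps and unit determinant. This matrix satisfies $PN^{-1}=I+O(\varepsilon)$ on the boundary of the disk and $\|P\|\le C(|\lambda-\lambda_e|+\varepsilon^{2/3})^{-1/4}$ inside. Outside the disks we put $P=N$.

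The matrix $\mathcal E=M^{(2)}P^{-1}$ has a jump $I+J$ on a contour that does not depend on $\varepsilon$. In the disks, $\|J\|\le C\varepsilon^{1/2}(|\lambda-\lambda_e|+\varepsilon^{2/3})^{-1/2}$. Elsewhere, $\|J\|\le C\varepsilon^{1/2}(1+|\lambda|)^{-3/2}$. Consequently,
$$\|J\|_{L^\infty}=O(\varepsilon^{1/6}),\qquad\|J\|_{L^1}=O(\varepsilon^{1/2}),\qquad\|J\|_{L^2}^2=O(\varepsilon|\ln\varepsilon|).$$
The singular integral equation for $\mathcal E$ is then solved by a Neumann series in $L^2$, and $\lim\lambda\mathcal E_{12}=O(\|J\|_{L^1}+\|J\|_{L^2}^2)$. Equation (8) gives the following result.

**At every regular point, the solution of Eq. (1) satisfies**
$$u(x,t)=Q(\Omega/\varepsilon)+O(\varepsilon^{1/2}).\tag{24}$$

The estimate is uniform on compact sets on which $\Theta$ and the band ends vary continuously and (i)–(iii) hold uniformly. For a single-phase wave, its leading term is given by Eqs. (19) and (21).

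## V. Hodograph transform and global quasi-simple solution

In this section we assume that
$$r\,\bar x_1'(r)\ \text{ is convex on }[0,r_m).\tag{25}$$
The second flank is arbitrary within our class, and the top may be smooth or a corner. Condition (25) implies that $\bar x_1'$ is nondecreasing, so the pulse breaks at $x=0$ at the time $t_{\rm WB}=\bar x_1'(0)/6=f'(0)/12$. By Eq. (4), $f$ is increasing and convex. It is strictly convex unless $\bar x_1$ is linear.

### A. Path of the small-amplitude edge

For $U=0$ we have $\Phi=x+12tz-f(z)$. The point is therefore regular, with no bands, if
$$x<x_l(t)=\inf_{0\le z<r_m}\,[f(z)-12tz].\tag{26}$$
For $t>t_{\rm WB}$ we denote the minimizing point by $z_l\in(0,r_m]$.

Similarly, for $x>\ell$ the choice $U=\tau$ gives $\operatorname{Re}\Phi=x-\ell+12tz+\hat\rho'>0$. These points are also regular, with no bands.

### B. Smooth region and path of the soliton edge

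Let $0<\xi<\ell$, $r=r_0(\xi)$, and $x=\xi-6rt$. The function
$$\Theta=\Lambda(\xi,\lambda)+4t\,p(\xi,\lambda)^3\tag{27}$$
equals $\theta+O(1/\lambda)$. For $z<r$ it satisfies $\operatorname{Re}\Theta=\rho$ and
$$U=\int_0^\xi\sqrt{(r_0-z)_+}\,dx'-4t(r-z)^{3/2}<\tau.$$
The interval $r<z<r_m$ is a void if $\xi<x_m$ and is saturated if $\xi>x_m$. On it,
$$\operatorname{Re}\Phi=\sqrt z\int_r^z\frac{6t-\bar x_i'(s)}{\sqrt{z-s}}\,ds,\tag{28}$$
with $i=1$ and $i=2$, respectively.

The ratio $U/(r-z)^{3/2}$ is nondecreasing in $z$. Indeed, the region $r_0<r$ contributes $\int_0^1\sqrt v\,\bar x_1'(z+v(r-z))\,dv$, and the contribution of the region $r_0\ge r$ has an increasing integrand. Hence $U>0$ for all $0\le z<r$ if $U(0)>0$, that is, if
$$t<T_0(\xi)=\frac1{4u_0^3(\xi)}\int_0^\xi u_0\,dx'.\tag{29}$$
For $\xi<x_m$ we have $4T_0=\int_0^1\sqrt v\,\bar x_1'(rv)\,dv\le\frac23\bar x_1'(r)$. The numerator in Eq. (28) is then strictly negative, whereas for $\xi>x_m$ it is strictly positive. So these points are regular when $\xi\ne x_m$.

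The function $T_0$ is nondecreasing and runs from $t_{\rm WB}$ to infinity. Put
$$\xi_r=\inf\{\xi:T_0(\xi)>t\},\qquad x_r(t)=\xi_r-6t\,r_0(\xi_r).$$
Then $\xi\mapsto x$ maps $(\xi_r,\ell)$ increasingly onto $(x_r,\ell)$. For $t\le t_{\rm WB}$ we have $x_l=x_r=0$.

### C. Solution inside the shock

We use the parameters $r_2$ and $\xi$, with $0\le r_2<r_3=r_0(\xi)$. Region $A$ is $\xi\le x_m$, and there we put $\nu=0$. Region $B$ is $\xi>x_m$, and there we put $\nu(z)=-\tau'(\sqrt z)>0$. Let
$$Y=\sqrt{(z-r_2)(z-r_3)}\sim z,\qquad\langle h\rangle=\frac1\pi\int_{r_2}^{r_3}\frac{h(s)\,ds}{|Y(s)|}.$$

We seek $g'$ as a function of $z$, with real part $f-x-12tz$ on $(r_2,r_3)$ and imaginary part $-\nu$ on $(r_3,r_m)$. It must be real on the rest of the real axis. Cauchy's formula gives
$$g'=-Y(z)\left[\Big\langle\frac{f(s)-x-12ts}{s-z}\Big\rangle+\frac1\pi\int_{r_3}^{r_m}\frac{\nu(s)\,ds}{Y(s)(s-z)}\right].\tag{30}$$
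Thus $\Phi=YH$, where
$$H(z)=12t-\Big\langle\frac{f(s)-f(z)}{s-z}\Big\rangle-\frac1\pi\int_{r_3}^{r_m}\frac{\nu(s)\,ds}{Y(s)(s-z)}.\tag{31}$$
The function $\tilde H=(\Phi+i\nu)/Y$ is real on both sides of $r_3$ and has no pole there, so it is analytic on $(r_2,r_m)$.

Two conditions remain: $g'$ must vanish at infinity, and $U$ must vanish on the central gap. They read
$$x+6t(r_2+r_3)=\langle f\rangle+\frac1\pi\int_{r_3}^{r_m}\frac{\nu\,ds}{Y},\tag{32}$$
$$\int_{r_2}^{r_3}|Y|H\,\frac{dz}{\sqrt z}=\int_{r_3}^{r_m}\nu\,\frac{dz}{\sqrt z}.\tag{33}$$
These linear equations define $t=T(r_2,\xi)$ and $x=X(r_2,\xi)$.

Both functions are continuous, and they are smooth for $r_2>0$, $\xi\neq x_m$. At a smooth top, continuity follows by dominated convergence, because Eq. (5) bounds the divided difference in Eq. (31) by $C(r_m-z)^{-3/4}(r_m-s)^{-1/4}$. At $r_2=0$ the function (27) solves the same boundary problem, and Eq. (33) says $U(0)=0$. Hence $\Theta$ then coincides with Eq. (27) at $t=T_0(\xi)$.

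Let $\partial_i=\partial/\partial r_i$, acting also through $X$ and $T$, and let $\{i,j\}=\{2,3\}$. The function $\partial_i\Theta'$ is analytic in $z$ off $[r_2,r_3]$ and imaginary on this interval. It has at most an inverse square-root singularity at $r_i$ and vanishes at $r_j$. At infinity it equals $12z\,\partial_iT+\partial_iX+O(1/z)$. By Eq. (33), its integral over the band with respect to $\lambda$ is zero. Therefore
$$\partial_i\Theta'=12\,\partial_iT\,\frac{(z-r_j)(z-\mu_j)}{Y},\tag{34}$$
where $\mu_j\in(r_2,r_3)$ is the mean of $z$ over the band with the weight $|z-r_j|/(|Y|\sqrt z)$. Expansion at infinity gives
$$\partial_iX=v_j\,\partial_iT,\qquad v_j=6(r_2+r_3)-12(r_j+\mu_j),\qquad v_3<v_2.\tag{35}$$

The moments $I_n=\int_{r_2}^{r_3}z^{n-1/2}|Y|^{-1}dz$ satisfy $3I_2=2(r_2+r_3)I_1-r_2r_3I_0$ and $I_1/I_0=r_3E(m)/K(m)$. Substituting these relations shows that $v_j=\partial_j(kV)/\partial_jk$ are the Whitham velocities of Ref. [7]. Comparison of the singular terms in Eq. (34) gives
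$$\partial_2T=\frac{H(r_2)}{24(\mu_3-r_2)},\qquad\partial_3T=-\frac{\tilde H(r_3)}{24(r_3-\mu_2)}.\tag{36}$$

We now check regularity for $r_2>0$ and $\xi\ne x_m$. If $\bar x_1$ is linear, then $T\equiv t_{\rm WB}$ in region $A$, and this region plays no role after breaking. In all other cases, Eq. (31) shows that $H$ is strictly decreasing, on $[0,r_m)$ in region $A$ and on $[0,r_3)$ in region $B$.

*Central gap.* By Eq. (33), $H(r_2)>0$. Since $Y<0$ on $[0,r_2)$, we have $\Phi<0$ there. Also $\partial_2T>0$ by Eq. (36), and this argument remains valid at $\xi=x_m$.

*Band.* The derivative $dU/d\lambda=|Y|H$ changes sign at most once, from plus to minus. Since $U\geq0$ at both ends, $U>0$ inside. Next, $\operatorname{Im}\partial_2\Theta'=12\,\partial_2T\,(r_3-z)(z-\mu_3)/|Y|$ is first negative and then positive, with zero integral. Hence $\partial_2U<0$. So $U$ is smaller than its value at $r_2=0$, which is smaller than $\tau$.

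*Outer gap in region $A$.* Equation (33) gives $H(r_3)<0$, so $H\le H(r_3)<0$ on $[r_3,r_m)$.

*Outer gap in region $B$.* For $z\ge r_3$, Eq. (34) gives
$$\partial_2\big(\sqrt{z-r_2}\,\tilde H\big)=12\,\partial_2T\,\frac{z-\mu_3}{\sqrt{z-r_2}}>0.$$
At $r_2=0$, Eq. (28) gives $\tilde H\ge12T_0$. Hence $\tilde H\ge12T_0>0$ for all $r_2$, and $\operatorname{Re}\Phi=Y\tilde H>0$.

Thus Eq. (15) and conditions (i)–(iii) hold. By Eq. (36), $T$ is strictly increasing in both $r_2$ and $\xi$.

### D. Expansion of the DSW region

Fix $t>t_{\rm WB}$. At fixed $r_2$, $T\to f'(r_2)/12$ as $\xi\to\bar x_1(r_2)$. As $\xi\to\bar x_2(r_2)$, Eq. (33) and $H\le12T$ force $T\to\infty$. So the equation $T=t$ has a solution $\xi(r_2)$ exactly when $r_2<z_l$. This solution is unique, continuous, and decreasing. Along it, Eq. (35) gives
$$\frac{dX}{dr_2}=(v_3-v_2)\,\partial_2T<0,$$
and $X=x_r$ at $r_2=0$.

It remains to show that $X\to x_l$ as $r_2\to z_l$. Suppose first that $z_l<r_m$. Then $\xi\to\bar x_1(z_l)$, because $T(z_l,\xi')>f'(z_l)/12=t$ for every $\xi'>\bar x_1(z_l)$. Equation (32) gives $X\to f(z_l)-12tz_l=x_l$.

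The case $z_l=r_m$ occurs only for a corner. In region $B$, Eq. (33) then gives $(r_m-r_3)^{3/2}\le C(r_3-r_2)^2$. The last term of Eq. (32) is at most $C\sqrt{(r_m-r_3)/(r_3-r_2)}$, which tends to zero. Again $X\to x_l$, so every $x\in(x_l,x_r)$ is attained exactly once.

Finally, the argument leading to Eq. (21), applied to $\partial_i\Theta$, gives $\partial_i\Omega=k(\partial_iX-V\partial_iT)$. Comparing this with the derivative of Eq. (21), we obtain
$$x-v_it=\frac{\partial_i(kW)}{\partial_ik},\qquad i=2,3.\tag{37}$$
These are the hodograph equations of Ref. [7]. Since $v_2\ne v_3$, they are equivalent to $x=X$, $t=T$. We combine this with Eq. (24) and solve Eq. (18) for $\lambda_1=0$.

**Under condition (25), for all $t>t_{\rm WB}$ and $x_l<x<x_r$, Eqs. (37) have exactly one solution with $0<r_2<r_3$ in the union of regions $A$ and $B$. In the shock,**
$$u=(\lambda_3-\lambda_2)\operatorname{cd}\!\left(\frac{(\lambda_3+\lambda_2)(x-Vt-W)}{\varepsilon},\ \frac{(\lambda_3-\lambda_2)^2}{(\lambda_3+\lambda_2)^2}\right)+O(\varepsilon^{1/2}).\tag{38}$$
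**For all $t\geq0$, $u=u_0(\xi)+O(\varepsilon^{1/2})$ on $x_r<x<\ell$, where $x=\xi-6tr_0(\xi)$, and $u=O(\varepsilon^{1/2})$ for $x<x_l$ and $x>\ell$. These estimates hold uniformly on compact sets that avoid the curves $x_l(t)$, $x_r(t)$, $x=\ell$, and the path $\xi=x_m$ of the maximum.**

By Landen's transformation, Eq. (38) is Eq. (19) with $\lambda_1=0$. This is the wave proposed in Ref. [7], and its phase constant is now proved to be zero.

## VI. Examples

After $x$ and $t$ are divided by $60$, the two pulses of Ref. [7] are supported on $[0,2]$ and correspond to $\varepsilon=1/60$.

For the triangular pulse $r_0=1-|x-1|$ we have $r\bar x_1'=r$, so condition (25) holds. Here $f=2z$ and $t_{\rm WB}=1/6$. Equations (26) and (29) give
$$x_l=2-12t,\qquad x_r=2-2^{2/3}(1+6t)^{1/3},$$
in agreement with Ref. [7].

For the parabolic pulse $r_0=x(2-x)$, the function $r\bar x_1'=r/(2\sqrt{1-r})$ is convex. We find
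$$\rho=\tfrac12\big[\lambda-(1-\lambda^2)\operatorname{artanh}\lambda\big],\qquad\tau=\tfrac\pi2(1-\lambda^2),\qquad t_{\rm WB}=\tfrac1{12}.$$
The soliton edge enters region $B$ at $T_0(1)=\pi/16$, again as in Ref. [7]. The arctangent in the expression for $\Psi^A$ given there should be a hyperbolic arctangent. By Section V, neither pulse ever develops a second phase.

The pulse $r_0=x(2-x)(1+x)$ on $[0,2]$ breaks at $t=1/14$ at the nonzero level $r_0(1/3)$, so it lies outside the quasi-simple theory. Its top is smooth. By the Appendix, Eq. (24) describes it at every time for almost every $x$.

## VII. Conclusion

We have shown that modulation theory gives the exact evolution of a localized mKdV pulse on the scale of one wavelength, with an error $O(\varepsilon^{1/2})$. For pulses obeying condition (25), this proves the quasi-simple theory of Ref. [7] for all times and fixes its phase. For general pulses with a smooth top, it holds almost everywhere for any number of phases.

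The estimates do not cover the transition layers along the exceptional curves, and they are not claimed to be uniform as $t\to\infty$. We have not computed their constants or shown that the exponent $1/2$ is optimal.

## Appendix: Evolution of a general pulse

Here the top is smooth and condition (25) is not assumed. We fix $t\ge0$ and show that almost every $x$ is regular. The analytic continuation arguments are in the spirit of Kuijlaars [22]. The use of monotonicity in a parameter follows the generic regularity results of Refs. [23,24].

### 1. Existence and monotonicity

Let $|\partial|=(-\partial_\lambda^2)^{1/2}$, so that $\operatorname{Re}g'=-|\partial|U$, and let $h=\theta'-\rho'$. We minimize
$$\tfrac12\int U\,|\partial|U\,d\lambda-\int hU\,d\lambda\quad\text{over }U\in H^{1/2}(\mathbb R),\ 0\le U\le\tau.\tag{A1}$$
This is a two-obstacle problem with $h$ and $|\partial|\tau$ in $L^2(-u_m,u_m)$. Its unique minimizer is nondecreasing in $h$ and obeys the Lewy–Stampacchia inequalities [25],
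$$\min(h,|\partial|\tau)\le|\partial|U\le\max(h,0)\quad\text{on }(-u_m,u_m).$$
Outside this interval, the integral formula for $|\partial|$ gives $|\partial|\tau\le|\partial|U\le0$. No part of $|\partial|U$ is concentrated at $\pm u_m$, because $|\partial|U\in H^{-1/2}$.

By Eq. (5), $\operatorname{Re}g'$ is therefore bounded, apart from at most logarithmic growth at $\pm u_m$. Hence $U\in H^1$, $g'$ belongs to the Hardy class $H^2$, and Eq. (15) holds. By uniqueness, $U$ is even. Since $h$ increases with $x$, $U$ is nondecreasing in $x$, and
$$\operatorname{Im}\Theta(\lambda;x')-\operatorname{Im}\Theta(\lambda;x)\ge(x'-x)\operatorname{Im}\lambda,\qquad x'>x.\tag{A2}$$

### 2. Interior contact points

Let $U(\lambda_0)=0$ with $|\lambda_0|<u_m$. Near $\lambda_0$ we have $\operatorname{Re}\Phi=0$ where $U>0$, and $\operatorname{Im}\Phi=U'=0$ almost everywhere else. Thus $q=\Phi^2$ is locally in the Hardy class $H^1$ and has real boundary values, so it is analytic at $\lambda_0$.

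The case $q(\lambda_0)<0$ is impossible at a minimum of $U$. If $q(\lambda_0)>0$, then $\lambda_0$ lies inside a void and $\Phi(\lambda_0)<0$. A simple zero of $q$ is a band end satisfying (iii). We show that multiple zeros occur only for a null set of $x$.

*Double zeros.* The leading coefficient of $q$ must be negative, since otherwise $\Phi$ would be real and change sign, contrary to Eq. (15). Hence $U>0$ for $0<|\lambda-\lambda_0|<1/n$ with some integer $n$. Consider two such pairs $(\lambda_0,x)$ and $(\lambda_0',x')$ with the same $n$ and $x<x'$.

If $0<|\lambda_0-\lambda_0'|<1/n$, then $0=U(\lambda_0';x')\ge U(\lambda_0';x)>0$, which is impossible. If $\lambda_0=\lambda_0'$, then $\operatorname{Im}(\Theta-\rho)=O(|\lambda-\lambda_0|^2)$ for both values of $x$, contrary to Eq. (A2). Each $n$ thus accounts for finitely many $x$.

*Zeros of order at least three, including $q\equiv0$.* For some $n$,
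$$|\operatorname{Im}(\Theta-\rho)|\le n|\lambda-\lambda_0|^{5/2}$$
in the upper half-disk of radius $1/n$. Take two such pairs with the same $n$ and $|\lambda_0-\lambda_0'|\le\delta<1/(2n)$. Equation (A2) at $\lambda=\lambda_0+i\delta$ gives $|x-x'|\le7n\delta^{3/2}$. Covering $(-u_m,u_m)$ by $O(1/\delta)$ intervals of length $\delta$, we see that these $x$ form a set of outer measure $O(n\delta^{1/2})$. Since $\delta$ is arbitrary, the set is null.

Points with $U=\tau$ are treated in the same way, using $\hat\Theta$ and $\hat\rho$. For almost every $x$, the bands and gaps are therefore locally finite in $(-u_m,u_m)$ and satisfy (ii) and (iii) there.

### 3. Ends of the spectral interval

For such $x$, continue $\rho$ and $\tau$ into an upper half-disk around $u_m$ by Eq. (5), and put
$$\Xi=\cosh(2\pi\Phi/\tau').$$
On bands $\operatorname{Re}\Phi=0$. On voids $\operatorname{Im}\Phi=0$, and on saturated intervals $\operatorname{Im}\Phi=\tau'$. For $\lambda>u_m$, Eq. (5) gives $\operatorname{Im}\Phi=\tau'/2$. Thus $\Xi$ is real on the whole diameter, and $\Xi\le-1$ to the right of $u_m$.

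The function $\Phi/\tau'$ is in the Hardy class $H^2$ of the half-disk. The modulus of its real part is at most $C\ln(1/|\lambda-u_m|)$ on the boundary, and hence inside. So $\Xi$ grows at most as a power and is meromorphic at $u_m$. Since $\Xi=1$ at every band end and $\Xi\not\equiv1$, there are finitely many band ends.

If a void adjoins $u_m$, then $\Theta'$ is analytic there while $\rho'\to\infty$, so (ii) holds. A saturated interval is the mirror case.

A band can adjoin $u_m$ for at most one $x$. Suppose it does so for $x<x'$, and let $\Delta=\Theta(\cdot\,;x')-\Theta(\cdot\,;x)$. Then $\Delta-\Delta(u_m)$ is imaginary to the left of $u_m$ and real to the right. It therefore behaves as $\gamma(\lambda-u_m)^{n+1/2}$ with real $\gamma\ne0$ and an integer $n\ge0$. By Eq. (A2), $\operatorname{Im}\Delta>0$ in the upper half-plane, which forces $n=0$ and $\gamma>0$. Then $U(\lambda;x')-U(\lambda;x)\sim\gamma\sqrt{u_m-\lambda}$, contradicting $U\le\tau=O(u_m-\lambda)$.

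**For every pulse of Section II A with a smooth top and every $t\ge0$, almost every $x$ is therefore regular, and Eq. (24) holds there.** The constant in the error term may depend on $(x,t)$.
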